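\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Real analyticity of line defects in the Ericksen model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider minimizers of Ericksen's energy for nematic liquid crystals in three dimensions, with director in the projective plane and elastic ratio $\kappa>1$. By work of Alper, Hardt, and Lin, the defect set is locally made of finitely many points and H\"older continuous curves. We show that outside a discrete set it is a smooth curve, real analytic when the bulk potential is real analytic, and that the blow-up at each point of this curve is unique. We first obtain $C^{1,\tau}$ regularity from the decay of an excess measured at all points and scales at once. We then take two components of a power of the order parameter as new coordinates, as Krummel did for two-valued harmonic functions, and prove tangential analyticity for the resulting singular system.
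\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We study the defect set of a nematic liquid crystal occupying a connected open set $\Omega\subseteq\R^3$. A configuration is a map $u=(s,n)$ into the cone obtained from $[0,\infty)\times\mathbb{RP}^2$ by collapsing $\{0\}\times\mathbb{RP}^2$ to a point. Here $s$ is the degree of orientation and $n$ is the director. The energy of Ericksen~\cite{Eri}, in the form proposed by Hardt and Lin~\cite{HL93}, is
\begin{equation}\label{energy}
 \int_\Omega \kappa|Ds|^2+s^2|Dn|^2+\Psi(s).
\end{equation}
Throughout, $\kappa>1$ is a constant and the potential $\Psi$ is smooth on an interval $[0,s_*)$, with $\Psi(0)=\Psi'(0)=0$. A \textit{minimizer} is a continuous $W^{1,2}_{\rm loc}$ map with $s<s_*$ and $s\not\equiv0$ whose energy cannot be lowered by a compactly supported change. Its \textit{defect set} is $\cZ=\{s=0\}$.

It is convenient to put
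\[
 a=\frac1{2\sqrt\kappa}\in\Big(0,\frac12\Big),\qquad v=s^{\sqrt\kappa}\,n .
\]
Then $v$ is a two-valued function, taking values in $\R^3/\pm$, and \eqref{energy} equals
\begin{equation}\label{energyv}
 \int_\Omega |v|^{4a-2}|Dv|^2+\Psi(|v|^{2a}).
\end{equation}
We give $\R^3/\pm$ the metric $\cG(v,v')=\min|v\pm v'|$. We write points of the domain as $X=(x,y)\in\C\times\R$ and values as $v=(v^h,v^3)\in\C\times\R$. The straight disclination of index $1/2$ is
\[
 V(x,y)=\pm(x^{1/2},0).
\]
A \textit{model} is a map $X\mapsto cRV(Q^{-1}X)$ with $c>0$ and $R,Q\in SO(3)$. Its zero set is a line, called its \textit{axis}. The models form a six-dimensional manifold $\cM$.

Lin~\cite{Lin} treated \eqref{energy}, with $n\in S^2$, as the energy of a map into a cone. He proved H\"older continuity of minimizers and used Almgren's frequency to bound the dimension of $\cZ$. Hardt and Lin~\cite{HL93} showed that for $n\in S^2$ and $\kappa>1$ all defects are isolated, and they introduced the projective version above, in which line defects occur. Alper, Hardt, and Lin~\cite{AHL} then proved that $\cZ$ is locally a finite union of points and H\"older continuous curves with finitely many crossings. Alper~\cite{Alp} proved that these curves have finite length. To our knowledge it has remained open whether they are even $C^1$. We will prove:

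\begin{thm}\label{main}
The defect set of a minimizer is a disjoint union $\cZ=\mathcal R\cup\mathcal S$, where:
\begin{enumerate}
\item[(i)] $\mathcal S$ has no accumulation point in $\Omega$.
\item[(ii)] $\mathcal R$ is an embedded one-dimensional $C^\infty$ submanifold. It is real analytic if $\Psi$ is real analytic at $0$.
\item[(iii)] For each $Z\in\mathcal R$ the maps $v_{Z,t}(X)=t^{-1/2}v(Z+tX)$ converge locally uniformly, as $t\downarrow0$, to a model $m_Z$. The map $Z\mapsto m_Z$ is $C^\infty$ on $\mathcal R$, and it is real analytic if $\Psi$ is real analytic at $0$.
\end{enumerate}
\end{thm}

The set $\mathcal S$ contains the isolated defects and any junctions of defect lines. We do not address the uniqueness of blow-ups at points of $\mathcal S$.

Theorem \ref{main} will be deduced from two local results. For $Z\in\cZ$, let $\hat v_{Z,t}$ be the positive multiple of $v_{Z,t}$ with $\int_{B_1}|\hat v_{Z,t}|^{4a}=1$. Define the \textit{flatness}
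\[
 \mathcal F(Z,t)=\inf\Big\{\sup_{B_1}\cG(\hat v_{Z,t},m): m\in\cM,\ \int_{B_1}|m|^{4a}=1\Big\}.
\]

\begin{thm}\label{c1thm}
Given a minimizer and a compact set $K\subset\Omega$, there exist $\delta>0$ and $\tau\in(0,a)$ with the following property. Suppose that $Z_0\in\cZ\cap K$, $t_0\le\delta$, and $\mathcal F(Z_0,t_0)\le\delta$. Then:
\begin{enumerate}
\item[(i)] $\cZ$ is a $C^{1,\tau}$ curve near $Z_0$.
\item[(ii)] For $Z\in\cZ$ near $Z_0$, the maps $v_{Z,t}$ converge locally uniformly to a model $m_Z$ whose axis is the tangent direction of $\cZ$ at $Z$.
\item[(iii)] Normalize so that $m_{Z_0}=V$, and let $E=\{1/4\le|x|\le4,\ |y|\le2\}$. For $Z,Z'\in\cZ$ near $Z_0$ and small $t,t'$,
\begin{equation}\label{asym}
 \|v_{Z,t}-v_{Z',t'}\|_{C^4(E)}\le C(t+t'+|Z-Z'|)^\tau,
\end{equation}
where we take the branches close to a common branch of $V$.
\end{enumerate}
\end{thm}

When $\kappa=1$ and $\Psi=0$, the function $v$ is a two-valued Dirichlet minimizer. The corresponding statement then follows from work of Krummel and Wickramasekera~\cite{KW}, which rests on the $L^2$ blow-up method of Simon~\cite{Sim93}. For $\kappa>1$ the equation is nonlinear, and we argue differently. We take as excess the largest relative distance from $v$ to a model over all defect points and all smaller scales. Blowing up at a point and scale where this excess is almost attained gives an entire solution of the linearized system, with logarithmic growth. A Liouville theorem shows that this solution is tangent to $\cM$, which is a contradiction. The position of the defect line is controlled by domain variations. After linearization they give the Neumann problem for $\op{div}(|x|^{2a-1}D\,\cdot\,)$ in a half-plane, familiar from~\cite{CS}.

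\begin{thm}\label{anthm}
In the situation of Theorem \ref{c1thm}, the curve $\cZ$ and the map $Z\mapsto m_Z$ are $C^\infty$ near $Z_0$. They are real analytic near $Z_0$ if $\Psi$ is real analytic at $0$.
\end{thm}

The idea behind Theorem \ref{anthm} comes from Krummel~\cite{Kru}. Building on Kinderlehrer, Nirenberg, and Spruck~\cite{KNS}, he straightened the branch set of a two-valued harmonic function by using two of its components as coordinates. He then estimated derivatives along the straightened set by a singular Schauder estimate and the majorants of Friedman~\cite{Fri}. Related transformations appear for thin obstacle problems in~\cite{KPS,KRS} and for $\mathbb Z_2$-harmonic spinors in~\cite{LPZ}. The order parameter $s$ vanishes to order $a$, but the power $v$ vanishes to order $1/2$, so Krummel's transformation applies to $v$. We keep the transformed system in variational form, so that it holds weakly across the straightened line. Its Schauder estimate then follows from the same Liouville theorem by scaling, as in~\cite{Sim97}. In place of repeated differentiation we use localized translations, a device of~\cite{Ang,EPS} that is also used in~\cite{KRS}.

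\section{Frequency and flatness of the defect set}\label{sec:freq}

Off $\cZ$, after a local choice of sign, $v$ is smooth and solves
\begin{equation}\label{EL}
 \op{div}(|v|^{4a-2}Dv)=(2a-1)|v|^{4a-4}|Dv|^2v+a|v|^{2a-2}\Psi'(|v|^{2a})v .
\end{equation}
Domain variations give, for all $W\in C^1_c(\Omega;\R^3)$,
\begin{equation}\label{stat}
 \int \mathcal T_{ik}D_iW^k+\Psi(s)\op{div}W=0,\qquad
 \mathcal T_{ik}=|v|^{4a-2}\big(|Dv|^2\delta_{ik}-2D_iv\cdot D_kv\big).
\end{equation}
Write $\Psi(s)=s^2\tilde\Psi(s)$. Then $\tilde\Psi$ is smooth, and it is analytic at $0$ if $\Psi$ is. If we dilate a ball of radius $t$ to unit size and divide $s$ by $\mu>0$, the potential becomes $t^2s^2\tilde\Psi(\mu s)$. Thus it is a perturbation of size $t^2$, however we normalize $v$.

The frequency function at $Z\in\cZ$ is
\[
 N(Z,t)=\frac{t\int_{B_t(Z)}\kappa|Ds|^2+s^2|Dn|^2}{\int_{\partial B_t(Z)}\kappa s^2}.
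\]
We say that a minimizer is homogeneous of degree $\alpha$ if $s$ is homogeneous of degree $\alpha$ and $n$ of degree $0$. Models have degree $a$. We use the following facts from~\cite{Lin,HL93,AHL}, in which $K\subset\Omega$ is compact.

\begin{enumerate}
\item[(P1)] $s$ does not vanish on any open set. For $Z\in\cZ\cap K$ and $0<t\le t'\le t_K$,
\[
 N(Z,t)\le N(Z,t')+Ct'(1+N(Z,t')).
\]
In particular $N(Z)=\lim_{t\downarrow0}N(Z,t)$ exists. If $\Psi=0$, then $N(Z,\cdot)$ is nondecreasing, and it is identically $\alpha$ exactly when $u$ is homogeneous of degree $\alpha$ about $Z$.
\item[(P2)] If $Z_j\in\cZ\cap K$ and $t_j\to0$, then a subsequence of $\hat v_{Z_j,t_j}$ converges to a minimizer on $\R^3$ with $\Psi=0$. The convergence is locally uniform and is smooth off the zeros of the limit. The associated maps into the cone converge strongly in $W^{1,2}_{\rm loc}$, so the frequency functions converge. If $Z_j\equiv Z$, the limit is homogeneous of degree $N(Z)$ and is called a \textit{blow-up} at $Z$.
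\item[(P3)] For a homogeneous minimizer with $\Psi=0$ and any zero $Y\neq0$, we have $N(Y)\le N(0)$. Equality implies invariance under translation along $Y$. Every blow-up at $Y$ is invariant along $Y$.
\item[(P4)] A homogeneous minimizer with $\Psi=0$ that vanishes at the origin and is invariant along a line is a model.
\end{enumerate}

Let $\Gamma$ be the closed set of non-isolated points of $\cZ$. A loop avoiding $\cZ$ is \textit{twisted} if $n$ has no continuous lift to $S^2$ along it. Circles around the axis of a model are twisted, and twisting persists under small uniform perturbations of $v$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $N(Z)\ge a$ for every $Z\in\Gamma$.
\item[(b)] An open ball in $\Omega$ that contains a twisted loop meets $\Gamma$.
\item[(c)] A homogeneous minimizer of degree $a$ with $\Psi=0$ that has a twisted loop is a model.
\end{enumerate}
\end{lemma}
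\begin{proof}
(a) Blow up along the distances from $Z$ to a sequence of other zeros. The limit has a zero $Y$ with $|Y|=1$. By (P3) and (P4) its frequency at $Y$ is $a$, and this is at most its degree $N(Z)$.

(b) If the ball misses $\Gamma$, its zeros form a closed discrete subset. The complement of such a set in a three-dimensional ball is simply connected.

(c) By (b) there is a zero $Y\ne0$, which is not isolated because of homogeneity. By (a), $N(Y)\ge a=N(0)$. Now apply (P3) and (P4).
\end{proof}

We apply (b) to small circles around the axis of an approximating model. This shows that for each $\gamma>0$, if $\mathcal F(Z,t)$ is small enough, there is a line $l$ through $Z$ with
\begin{equation}\label{haus}
 \op{dist}(X,l)\le\gamma t\ \text{ for }X\in\cZ\cap B_t(Z),\qquad
 \op{dist}(X,\Gamma)\le\gamma t\ \text{ for }X\in l\cap B_t(Z).
\end{equation}
The next lemma is of the type used for Reifenberg's theorem in~\cite{HL90,AHL}. We prove the form that we need.

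\begin{lemma}\label{persist}
For each $\varepsilon>0$ there is $\delta>0$ such that the following holds. If $Z\in\cZ\cap K$, $t\le\delta$, and $\mathcal F(Z,t)\le\delta$, then every $Z'\in\cZ\cap B_{t/4}(Z)$ lies in $\Gamma$ and satisfies $\mathcal F(Z',t')\le\varepsilon$ for all $t'\le t/4$.
\end{lemma}
\begin{proof}
Consider sequences with $t_j\to0$ and $\mathcal F(Z_j,t_j)\to0$. We may assume that $\hat v_{Z_j,t_j}$ converges to a model on $B_1$.

First let $Z_j'\in\Gamma\cap B_{t_j/2}(Z_j)$. After rescaling, these points approach the axis. Hence $\mathcal F(Z_j',t_j/4)\to0$ and $N(Z_j',t_j/4)\to a$. We claim that $\sup_{t'\le t_j/4}\mathcal F(Z_j',t')\to0$. If not, then by continuity in $t'$ there is a subsequence with $\mathcal F(Z_j',t_j')=\varepsilon'$ for some $t'_j\le t_j/4$. Here $\varepsilon'>0$ is fixed and may be taken as small as we like. Necessarily $t_j'/t_j\to0$. By (P1) and Lemma \ref{basic}(a), any limit of $\hat v_{Z_j',t_j'}$ has frequency function identically $a$ at the origin. It has a twisted loop because $\varepsilon'$ is small. By Lemma \ref{basic}(c) it is a model, which contradicts $\varepsilon'>0$.

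Now suppose that $Z_j'\in B_{t_j/4}(Z_j)$ are isolated zeros. By \eqref{haus}, $d_j=\op{dist}(Z_j',\Gamma)=o(t_j)$. Let $Z_j''\in\Gamma$ be a nearest point. By the claim, $\mathcal F(Z_j'',2d_j)\to0$. Then \eqref{haus} gives $\op{dist}(Z_j',\Gamma)=o(d_j)$, which is absurd.
\end{proof}

Granting the two local theorems, we can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R$ be the set of zeros at which some blow-up is a model, and let $\mathcal S=\cZ\setminus\mathcal R$. Theorems \ref{c1thm} and \ref{anthm} apply at every point of $\mathcal R$. They show that $\mathcal R$ is open in $\cZ$ and give (ii) and (iii).

Suppose that $Z_j\in\mathcal S$ converge to $Z\in\Omega$, with $\rho_j=|Z_j-Z|>0$. Along a subsequence, $\hat v_{Z,\rho_j}$ converges to a blow-up and $(Z_j-Z)/\rho_j$ converges to a zero $Y\neq0$ of it. By (P3) and (P4), the flatness of this blow-up at $(Y,t)$ is less than $\delta/2$ for some $t>0$. So $\mathcal F(Z_j,t\rho_j)<\delta$ for large $j$. Theorem \ref{c1thm} then gives $Z_j\in\mathcal R$, a contradiction.
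\end{proof}

\section{The linearized system}\label{sec:linear}

Write $x=re^{i\theta}$ and $\xi=r^{1/2}e^{i\theta/2}$, with $\theta\in\R/4\pi\mathbb Z$. Unless another model is named, the axis is $\{x=0\}$. A function of $(r,\theta,y)$ is \textit{even} or \textit{odd} according as $\theta\mapsto\theta+2\pi$ preserves it or reverses its sign. Subscripts $\bar x$ and $y$ denote derivatives, with $\partial_{\bar x}=\frac12e^{i\theta}(\partial_r+ir^{-1}\partial_\theta)$.

A \textit{pair} $w=(\psi,\omega)$ consists of an even complex function and an odd real function, defined off the axis. It represents the variation
\begin{equation}\label{variation}
 \big(-\psi/(2\xi),\ r^{1/2}\omega\big)
\end{equation}
of $V=(\xi,0)$. Thus $\psi$ is a horizontal displacement of the domain and $\omega$ is a tilt of the director out of its plane. The \textit{jet} of $w$ is $Jw=(D\psi,\omega,rD\omega)$.

The translates of models form an eight-dimensional manifold. Its tangent space at $V$ consists of the pairs
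\begin{equation}\label{kernel}
 \psi=b_0+b_1y+c_0x,\qquad \omega=\op{Re}(c_1e^{i\theta/2}),\qquad b_0,b_1,c_0,c_1\in\C,
\end{equation}
and those with $b_0=0$ are tangent to $\cM$. Fix a Riemannian distance $\varrho$ on $\cM$ that is invariant under multiplication by positive constants and under rotations of the domain and the target.

\begin{lemma}\label{rigid}
For each $c>0$ there are $\eta_0,C>0$ with the following property. Let $m,m'\in\cM$ and $|Y|\le1$. Let $B\subset B_2$ be a ball of radius $c$ at distance at least $c$ from the axis of $m$. If $\cG(m(X),m'(X-Y))\le\eta|m(X)|$ on $B$ with $\eta\le\eta_0$, then
\[
 \varrho(m,m')+\op{dist}(Y,\op{axis}m)\le C\eta .
\]
\end{lemma}
\begin{proof}
We may take $m=V$. The squared length of a translated model is a constant times the distance to its axis. So its restriction to a ball determines the axis, and then determines the whole map by analytic continuation. By compactness, $m'(\cdot-Y)$ is therefore close to $V$ among translated models when $\eta_0$ is small. No nonzero pair \eqref{kernel} vanishes on a ball, so restriction to $B$ is an immersion at $V$. This gives the linear bound.
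\end{proof}

A \textit{test pair} is a pair $\zeta=(W,\eta)$ with $W\in C^1_c(\R^3;\C)$ and with $\eta$ of class $C^1$ and compactly supported off the axis. We stress that $W$ need not vanish on the axis. Set
\begin{gather}
 q(w)=|\psi_{\bar x}|^2+\tfrac14|\psi_y|^2+\big|rD\omega+\tfrac12\omega Dr\big|^2+\big(a-\tfrac12\big)\omega^2,\label{quad}\\
 \mathcal B(w,\zeta)=\int r^{2a-2}\,\frac{d}{d\epsilon}\Big|_{\epsilon=0}q(w+\epsilon\zeta)\,dX.\nonumber
\end{gather}
The weight $r^{2a-2}$ is locally integrable. If $\mathcal B(w,\zeta)=0$ for all test pairs, then off the axis
\begin{equation}\label{lin}
 \Delta\psi+\frac{4(a-1)}{x}\psi_{\bar x}=0,\qquad \op{div}(r^{2a}D\omega)+\tfrac14r^{2a-2}\omega=0 .
\end{equation}

\begin{lemma}[Liouville theorem]\label{liouville}
Let $0<\tau<a$. Suppose that $\mathcal B(w,\zeta)=0$ for all test pairs $\zeta$ and that
\begin{equation}\label{growth}
 |D\psi|+|\omega|\le C(1+|X|)^{2\tau}r^{-\tau}.
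\end{equation}
Then $w$ has the form \eqref{kernel}.
\end{lemma}
\begin{proof}
Expand $\psi=\sum_{j\in\mathbb Z}\psi_j(r,y)e^{ij\theta}$ and $\omega=\sum_{j\in1/2+\mathbb Z}\omega_j(r,y)e^{ij\theta}$. By \eqref{lin}, the functions $f=r^{a-1}\psi_j$ and $f=r^a\omega_j$ solve
\[
 f_{rr}+r^{-1}f_r-\nu^2r^{-2}f+f_{yy}=0,
\]
with $\nu=|j-1+a|$ in the first case and $\nu=(a^2+j^2-1/4)^{1/2}$ in the second. Thus $\nu=1-a$ for $\psi_0$, $\nu=a$ for $\psi_1$ and $\omega_{\pm1/2}$, and $\nu>1$ for all other coefficients.

Let $\hat f(r,k)$ be the Fourier transform in $y$, regarded as a distribution on $\{k\ne0\}$. Let $\mathcal K(r,k)=K_\nu(|k|r)$, where $K_\nu$ is the modified Bessel function. Both $\hat f$ and $\mathcal K$ solve the same equation in $r$, so $r(\mathcal K\hat f_r-\mathcal K_r\hat f)$ is independent of $r$. By \eqref{growth} and interior estimates, $f$ and $f_r$ grow polynomially, whereas $\mathcal K$ and its derivatives decay exponentially as $r\to\infty$. So this Wronskian vanishes, and
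\begin{equation}\label{bessel}
 \hat f(r,k)=c(k)K_\nu(|k|r)\quad\text{on }\{k\neq0\}
\end{equation}
for some distribution $c$. Recall that $r^\nu K_\nu(|k|r)$ converges smoothly on $\{k\neq0\}$, as $r\downarrow0$, to a positive multiple of $|k|^{-\nu}$.

Consider any coefficient other than $\psi_0$. Since $|\psi_j|\le r\sup_\theta|D\psi|$ for $j\ne0$, we have
\[
 |f|\le Cr^{a-\tau}(1+|X|)^{2\tau}.
\]
Letting $r\downarrow0$ in \eqref{bessel} gives $c=0$. Hence $f$ is a polynomial in $y$ for each $r$, and it is constant in $y$ because $2\tau<1$. So $f=Ar^\nu+Br^{-\nu}$. The bound forces $B=0$. Since $a+\tau<1$, it also forces $A=0$ unless $\nu=a$. This accounts for the terms $c_0$ and $c_1$ in \eqref{kernel}.

It remains to treat $\psi_0$. Test pairs $(W,0)$ with $W$ independent of $\theta$ give
\[
 \int_\R\int_0^\infty r^{2a-1}D\psi_0\cdot D\overline W\,dr\,dy=0 .
\]
Let $W$ approximate $1_{[0,r]}$ times a function of $y$. We obtain, as tempered distributions in $y$,
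\begin{equation}\label{neumann}
 r^{2a-1}\partial_r\psi_0(r,\cdot)=-\partial_y\int_0^rt^{2a-1}\partial_y\psi_0(t,\cdot)\,dt .
\end{equation}
By \eqref{growth} the right side tends to zero as $r\downarrow0$. On the other hand, \eqref{bessel} and the identity $(t^{1-a}K_{1-a}(t))'=-t^{1-a}K_a(t)$ give
\[
 r^{2a-1}\partial_r\hat\psi_0=-c(k)\,|k|\,r^aK_a(|k|r).
\]
Hence $c=0$ here too. So $\psi_0$ is a polynomial in $y$, of degree at most one by \eqref{growth}. Now \eqref{neumann} gives $\partial_r\psi_0=0$, and therefore $\psi_0=b_0+b_1y$.
\end{proof}

\section{Decay of excess and proof of Theorem \ref{c1thm}}\label{sec:decay}

In this section the minimizer is fixed, and all points lie in a fixed compact subset of $\Omega$. Let $d=\op{dist}(\cdot,\Gamma)$. For $Z\in\Gamma$ define
\begin{gather*}
 \beta(Z,t)=t+\inf_{m\in\cM}\ \sup\Big\{\frac{\cG(v(X),m(X-Z))}{|v(X)|}:X\in B_t(Z),\ d(X)\ge\frac t{100}\Big\},\\
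 M(Z,t)=\sup\{\beta(Z',t'):Z'\in\Gamma\cap B_t(Z),\ t'\le t\}.
\end{gather*}
Choose $m_{Z,t}\in\cM$ for which the supremum in the first line is at most $\beta(Z,t)$. By \eqref{haus}, $\beta(Z,t)$ is small when $t+\mathcal F(Z,t)$ is small.

\begin{lemma}\label{compare}
There are $\varepsilon_0,C>0$ such that the following hold whenever $t+\mathcal F(Z,t)\le\varepsilon_0$.
\begin{enumerate}
\item[(a)] If $X\in B_{t/2}(Z)$ and $d(X)\ge t/50$, then for matching branches and $k\le4$,
\[
 t^k\big|D^kv(X)-D^km_{Z,t}(X-Z)\big|\le C\beta(Z,t)\,|m_{Z,t}(X-Z)|.
\]
\item[(b)] Suppose also that $Z'\in\Gamma$ and $t'+\mathcal F(Z',t')\le\varepsilon_0$. If either $Z'=Z$ and $t/2\le t'\le t$, or $|Z'-Z|\le t/2$ and $t'=t$, then
\[
 \varrho(m_{Z,t},m_{Z',t'})+t^{-1}\op{dist}(Z'-Z,\op{axis}m_{Z,t})\le C\big(\beta(Z,t)+\beta(Z',t')\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale to unit size and normalize $v$. By (P2), on the ball of radius $1/400$ about the point in (a), both $v$ and the model are bounded away from zero and have bounded derivatives. The model solves \eqref{EL} with $\Psi=0$. So the difference solves a linear system whose principal part is the Laplacian and whose right side is $O(t^2)$ in $C^4$. Interior estimates give (a).

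In (b), the regions defining the two excesses share a ball of radius comparable to $t$, at a comparable distance from the axis. Apply Lemma \ref{rigid} there.
\end{proof}

\begin{lemma}[Decay of excess]\label{decay}
There are $\varepsilon_1,\vartheta\in(0,1)$ with the following property. Let $Z\in\Gamma$ and $t\le\varepsilon_1$. If $\mathcal F(Z',t')\le\varepsilon_1$ for all $Z'\in\Gamma\cap B_t(Z)$ and $t'\le t$, then $M(Z,\vartheta t)\le\frac12M(Z,t)$.
\end{lemma}
\begin{proof}
Suppose that this fails for $\varepsilon_1=\vartheta=1/j$ at $(Z_j,t_j)$. Put $M_j=M(Z_j,t_j)$, so that $t_j\le M_j\to0$. There are $Z_j'\in\Gamma\cap B_{t_j/j}(Z_j)$ and $t_j'\le t_j/j$ with
\begin{equation}\label{notsmall}
 \beta(Z_j',t_j')>M_j/2 .
\end{equation}
Apply similarities of the domain and the target so that $(Z_j',t_j')$ becomes $(0,1)$ and $m_{Z_j',t_j'}$ becomes $V$. Denote the resulting objects by $v_j$, $\Gamma_j$, $d_j$. The potential is now of size $(t_j')^2=o(M_j)$. For each $R$ and all large $j$, the excess is at most $M_j$ and the flatness is at most $1/j$ at all $Z\in\Gamma_j\cap B_R$ and all scales $t\le R$.

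\medskip\noindent\textit{Step 1: the limit.} Given such $(Z,t)$, put $\rho=2(1+|Z|+t)$ and $\ell=\log(\rho^2/t)$. Pass from $(0,1)$ to $(0,\rho)$ by doubling the scale, then to $(Z,\rho)$, and then to $(Z,t)$ by halving. This takes at most $C\ell$ steps. Lemma \ref{compare}(b) gives, for $j$ large depending on $R$,
\begin{equation}\label{chain}
 \varrho(m_{Z,t},V)\le CM_j\ell,\qquad \op{dist}(Z,\op{axis}V)\le CM_j\rho\,\ell,
\end{equation}
with $C$ independent of $R$. Together with \eqref{haus}, this shows that $\Gamma_j$ converges to the axis, locally in Hausdorff distance.

For $X\notin\Gamma_j$ we use Lemma \ref{compare}(a) with $Z$ a nearest point of $\Gamma_j$ and $t=4d_j(X)$. Combined with \eqref{chain}, it shows that $(v_j-V)/M_j$ is bounded in $C^4$ on compact sets off the axis. A subsequence converges in $C^3_{\rm loc}$ to a field of the form \eqref{variation}, for some pair $w=(\psi,\omega)$.

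Near a given point, split $v_j-V$ into $m_{Z,t}(\cdot-Z)-V$ and $v_j-m_{Z,t}(\cdot-Z)$. After division by $M_j$, the first term subconverges to a pair \eqref{kernel} with $|b_1|+|c_0|+|c_1|\le C\ell$. The second contributes at most $C$ to $|D\psi|+|\omega|$ and at most $Cr$ to $|\psi|$. Therefore
\[
 |D\psi|+|\omega|\le C\log\big(4(1+|X|)^2/r\big),
\]
which implies \eqref{growth}.

\medskip\noindent\textit{Step 2: the equation.} We claim that $\mathcal B(w,\zeta)=0$ for all test pairs. Since $|V|^2=r$ and $|DV|^2=1/(2r)$, the third component of \eqref{EL} linearizes to
\[
 \op{div}\big(r^{2a-1}D(r^{1/2}\omega)\big)=\big(a-\tfrac12\big)r^{2a-5/2}\omega .
\]
This is the second equation in \eqref{lin}, so the claim holds for $\zeta=(0,\eta)$.

Next let $W\in C^1_c(B_R;\C)$, and regard it as a horizontal vector field in \eqref{stat}. On compact sets off the axis, $v_j^3$, $\partial_{\bar x}v_j^h$ and $\partial_yv_j^h$ are $O(M_j)$ in $C^1$. Up to an error $O(M_j^2)$, we therefore have
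\[
 \mathcal T_{ik}D_iW^k=-|v_j|^{4a-2}\op{Re}\Big(8\,\partial_xv_j^h\,\overline{\partial_{\bar x}v_j^h}\,W_{\bar x}+2\,\partial_xv_j^h\,\overline{\partial_yv_j^h}\,W_y\Big).
\]
It follows that, uniformly on such sets,
\begin{equation}\label{Tlimit}
 M_j^{-1}\mathcal T_{ik}D_iW^k\to r^{2a-2}\op{Re}\big(2\overline{\psi_{\bar x}}W_{\bar x}+\tfrac12\overline{\psi_y}W_y\big).
\end{equation}
The right side is the integrand of $\mathcal B(w,(W,0))$, and it is integrable by \eqref{growth}.

We must rule out concentration near the axis. A model is conformal on the planes orthogonal to its axis. Its tensor $\mathcal T$ is thus its energy density times $e\otimes e$, where $e$ is the unit direction of its axis. By \eqref{chain}, the horizontal part of $e$ for $m_{Z,t}$ is at most $CM_j\ell$, and the factor $c$ in $m_{Z,t}$ is at most $\exp(CM_j\ell)$. With Lemma \ref{compare}(a) we get, for $k=1,2$ and large $j$,
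\[
 |\mathcal T_{ik}|\le C_RM_j(1+|\log d_j|)\,d_j^{\,2a-2-CM_j}\le C_RM_j\,d_j^{\,3a/2-2}\quad\text{on }B_R\cap\{0<d_j\le1\}.
\]
Fix a small $\gamma>0$. By \eqref{haus}, for large $j$ each set $\Gamma_j\cap B_t(Z)$ is covered by at most $C/\gamma\le\gamma^{-1-a}$ balls of radius $\gamma t$ centered on $\Gamma_j$. Iterating gives $|B_R\cap\{d_j<t\}|\le C_Rt^{2-a}$. Summing over dyadic values of $d_j$, we find
\[
 M_j^{-1}\int_{\{d_j<\sigma\}}|\mathcal T_{ik}D_iW^k|\le C_W\sigma^{a/2}\quad\text{for }0<\sigma<1 .
\]
Now divide \eqref{stat} by $M_j$, let $j\to\infty$ using \eqref{Tlimit}, and then let $\sigma\downarrow0$. The potential term is $o(M_j)$, so $\mathcal B(w,(W,0))=0$.

\medskip\noindent\textit{Step 3: conclusion.} By Lemma \ref{liouville}, $w$ has the form \eqref{kernel}. Apply the splitting of Step 1 with $Z=0$ and a small fixed $t$. The model $m_{0,t}$ has its axis through the origin, so $|\psi|\le Ct(1+|\log t|)$ on the circle $\{r=t/4,\ y=0\}$. Hence $b_0=0$, and $w$ is tangent to $\cM$. We can thus choose $m_j\in\cM$ with $v_j-m_j=o(M_j)$ on compact sets off the axis. Since also $t_j'=o(M_j)$, this contradicts \eqref{notsmall}.
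\end{proof}

\begin{proof}[Proof of Theorem \ref{c1thm}]
Choose $\delta$ by Lemma \ref{persist}. Then every $Z\in\cZ\cap B_{t_0/8}(Z_0)$ lies in $\Gamma$, and Lemmas \ref{compare} and \ref{decay} apply at $(Z,t)$ for all $t\le t_0/8$. Choose $\tau\in(0,a)$ with $\vartheta^\tau\ge1/2$. Iterating Lemma \ref{decay} gives $\beta(Z,t)\le Ct^\tau$.

Summing Lemma \ref{compare}(b) over dyadic scales, we see that $m_{Z,t}$ converges to some $m_Z\in\cM$, with $\varrho(m_{Z,t},m_Z)\le Ct^\tau$. The same lemma at scale $2|Z-Z'|$ then gives
\begin{equation}\label{holder}
 \varrho(m_Z,m_{Z'})\le C|Z-Z'|^\tau,\qquad \op{dist}(Z'-Z,\op{axis}m_Z)\le C|Z-Z'|^{1+\tau}.
\end{equation}
Normalize so that $Z_0=0$ and $m_0=V$. By \eqref{holder}, near the origin $\cZ$ meets each horizontal plane at most once. Each small horizontal disc bounded by a twisted circle contains a zero. So $\cZ$ is a graph $\{(g(y),y)\}$ near the origin, and \eqref{holder} shows that $g\in C^{1,\tau}$, with the stated tangent lines.

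Lemma \ref{compare}(a) at scale $10t$ gives $\|v_{Z,t}-m_Z\|_{C^4(E)}\le Ct^\tau$. With \eqref{holder} this proves \eqref{asym}. Finally, any blow-up at $Z$ agrees on $E$ with a multiple of $m_Z$. So it has degree $a$ and a twisted loop, and it is a model by Lemma \ref{basic}(c). It is then that multiple of $m_Z$ everywhere, which gives the locally uniform convergence in (ii).
\end{proof}

\section{Partial Legendre transformation}\label{sec:plt}

We turn to Theorem \ref{anthm}. Normalize so that $Z_0=0$ and $m_0=V$. Replace $v$ by $v_{0,\lambda}$, where $\lambda>0$ is small and will be fixed in Section~\ref{sec:higher}. The potential becomes $\lambda^2s^2\tilde\Psi(\lambda^as)$. Put $\varepsilon=\lambda^\tau$. In $B_{1000}$ the defect set is the graph of a function $g$ with $g(0)=0$ and $|g'|\le C\varepsilon$. By \eqref{asym}, for zeros $Z,Z'$ in this ball and $t,t'\le1000$,
\begin{equation}\label{asym2}
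 \|v_{Z,t}-V\|_{C^4(E)}\le C\varepsilon,\qquad \|v_{Z,t}-v_{Z',t'}\|_{C^4(E)}\le C\varepsilon(t+t'+|Z-Z'|)^\tau .
\end{equation}
Constants from now on are independent of $\lambda$.

Following~\cite{Kru}, we use the two components $v^h$ as coordinates. We square them to obtain a single-valued map:
\[
 H(x,y)=\big(v^h(x,y)^2,\ y\big).
\]
For a function $F$ and $p=(t,y)\in(0,\infty)\times\R$, write $F_p(X)=F((0,y)+tX)$. Also put
\[
 \langle p,p'\rangle=t+t'+|y-y'|,\qquad A'=\{1/3<r<3,\ |y|<3/2\}.
\]

\begin{lemma}\label{hodo}
If $\lambda$ is small, $H$ is bi-Lipschitz on $B_{500}$. It has an inverse $\Phi=(\phi,y)$ on $B_{400}$, which is smooth off the axis. We have
\begin{equation}\label{normalform}
 \phi(0,y)=g(y),\qquad v\circ\Phi=\pm(\xi,\ r^{1/2}\omega_0)
\end{equation}
for an odd function $\omega_0$. The jet $G=J(\phi-x,\omega_0)$ satisfies, for $t,t',|y|,|y'|\le50$,
\begin{equation}\label{Gest}
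 \|G_p\|_{C^2(A')}\le C\varepsilon,\qquad \|G_p-G_{p'}\|_{C^2(A')}\le C\varepsilon\langle p,p'\rangle^\tau .
\end{equation}
\end{lemma}
\begin{proof}
For $Z=(g(y),y)$, the rescaled map $H_{Z,t}(X)=t^{-1}(H(Z+tX)-H(Z))$ is the map $H$ formed from $v_{Z,t}$. The map formed from $V$ is the identity. By \eqref{asym2}, $H_{Z,t}$ is within $C\varepsilon$ of the identity in $C^4(E)$. Every point of $B_{500}\setminus\cZ$ lies in some set $Z+tE$, so $|DH-I|\le C\varepsilon$ off the curve $\cZ$. Since $H$ is continuous and $H(0)=0$, the first assertions and \eqref{normalform} follow.

For $p=(t,y)$ we have, on $A'$,
\[
 (D\Phi)_p=D(H_{Z,t}^{-1}),\qquad (\omega_0)_p=\big(v^3_{Z,t}/|v^h_{Z,t}|\big)\circ H_{Z,t}^{-1}.
\]
Inversion and composition are Lipschitz operations from $C^4$ to $C^3$ near the identity. So \eqref{Gest} follows from \eqref{asym2}.
\end{proof}

We now rewrite the energy. Let $\tilde\Phi$ be any bi-Lipschitz map with $D\tilde\Phi$ close to $I$, and suppose that $v\circ\tilde\Phi=\pm(\xi,r^{1/2}\omega)$ with $\omega$ and $rD\omega$ small. Changing variables in \eqref{energyv}, the energy becomes
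\begin{equation}\label{transenergy}
 \int r^{2a-2}L\big(D\tilde\Phi,\ \omega,\ rD\omega,\ \lambda^2r^2,\ \lambda^ar^a\big)\,dX,
\end{equation}
where
\begin{align*}
 L(P,\omega,z,\sigma_1,\sigma_2)=\det P\,\Big[&(1+\omega^2)^{2a-1}\Big(\tfrac14\big|(P^{-1})^h\big|^2+\big|(z+\tfrac12\omega Dr)P^{-1}\big|^2\Big)\\
 &+\sigma_1(1+\omega^2)^{2a}\,\tilde\Psi\big(\sigma_2(1+\omega^2)^a\big)\Big].
\end{align*}
Here $z$ is a row vector and $(P^{-1})^h$ consists of the first two rows of $P^{-1}$. Thus $L$ is a polynomial in $Dr$ whose coefficients are smooth near $(I,0,0,0,0)$. They are analytic there if $\Psi$ is analytic at $0$.

Let $\mathcal P$ denote the gradient of $L$ with respect to the first two rows of $P$, the variable $\omega$, and the variable $z$. For a function $F$ with the same shape and parity as a jet, write
\[
 (F,\zeta)=\int r^{2a-2}F\cdot J\zeta\,dX .
\]
Let $\zeta=(W,\eta)$ be a test pair supported in the domain of $\tilde\Phi$. For small $\epsilon$, the map $\tilde\Phi+\epsilon(W,0)$ is bi-Lipschitz and has the same image as $\tilde\Phi$. Together with $\omega+\epsilon\eta$ it defines a competitor for $v$, whose energy is again given by \eqref{transenergy}. As $r^{2a-2}$ is locally integrable, we may differentiate in $\epsilon$. Minimality gives the transformed system
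\begin{equation}\label{transsys}
 \big(\mathcal P(D\tilde\Phi,\omega,rD\omega,\lambda^2r^2,\lambda^ar^a),\ \zeta\big)=0 .
\end{equation}

To find its linearization, let $\tilde\Phi=(x+\psi,y)$, and let $S$ be the horizontal $2\times2$ block of $P=D\tilde\Phi$. Then
\begin{align*}
 \big|(P^{-1})^h\big|^2\det P&=2\,\frac{|1+\psi_x|^2+|\psi_{\bar x}|^2}{|1+\psi_x|^2-|\psi_{\bar x}|^2}+|S^{-1}\psi_y|^2\det S\\
 &=2+4|\psi_{\bar x}|^2+|\psi_y|^2+O(|D\psi|^3).
\end{align*}
Therefore, with $w=(\psi,\omega)$ and $q$ as in \eqref{quad},
\begin{equation}\label{hessian}
 L(D\tilde\Phi,\omega,rD\omega,0,0)=\tfrac12+q(w)+O(|Jw|^3).
\end{equation}
So the linearization of \eqref{transsys} at the model is $\mathcal B(w,\zeta)=0$.

\section{Schauder estimate at the axis}\label{sec:schauder}

The following space is a variant of the spaces in~\cite{Kru}. Its elements may have a direction-dependent limit at the axis. Let $A=\{1/2<r<2,\ |y|<1\}$. Norms on $A$ are taken on its double cover.

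\begin{defn}
$\cH$ is the space of functions $F(r,\theta,y)$, $r>0$, for which
\[
 \|F\|_{\cH}=\sup_p\|F_p\|_{C^{0,\tau}(A)}+[F]<\infty,\qquad [F]=\sup_{p,p'}\frac{\|F_p-F_{p'}\|_{C^{0,\tau}(A)}}{\langle p,p'\rangle^\tau}.
\]
We use the same symbol for vector-valued functions.
\end{defn}

For $F\in\cH$, the functions $F_{(t,y)}$ converge as $t\downarrow0$ to a limit $F^y$. Comparing $F_{(t,y)}$ with $F_{(bt,y)}$ and $F_{(t,y+bt)}$ shows that $F^y$ depends only on $\theta$. The space $\cH$ contains $Dr$ and every smooth compactly supported function on $\R^3$. Since $\tau<a$, it also contains the products of the latter with $r^a$.

\begin{lemma}\label{nemytskii}
If $f$ is smooth near $0\in\R^N$, then $F\mapsto f(F)$ is a smooth map from a neighborhood of $0$ in $\cH$ to $\cH$. If $f$ is real analytic, so is this map.
\end{lemma}
\begin{proof}
$\cH$ is a Banach algebra, up to an equivalent norm, because $C^{0,\tau}(A)$ is. This settles the analytic case. Writing $f(F_p)-f(F_{p'})$ as an integral of $Df$ times $F_p-F_{p'}$ gives $\|f(F)\|_{\cH}\le C\|f\|_{C^2}$ for small $F$. Apply this bound to the coefficients and the remainder in Taylor's formula for $f$.
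\end{proof}

Let $\mathcal X$ be the Banach space of pairs $w$ that are supported in $\overline{B_1}$ and have $Jw\in\cH$, with norm $\|Jw\|_{\cH}$. The component $\psi$ of such a pair extends to a Lipschitz function on $\R^3$.

\begin{lemma}[Schauder estimate]\label{schauder}
There is $C_0$ such that the following holds. If $w\in\mathcal X$, $F\in\cH$, and
\begin{equation}\label{inhom}
 \mathcal B(w,\zeta)=(F,\zeta)\quad\text{for all test pairs }\zeta,
\end{equation}
then $\|w\|_{\mathcal X}\le C_0\|F\|_{\cH}$.
\end{lemma}
\begin{proof}
Since $(Jw)_p=0$ when $t\ge2$ or $|y|\ge3$, it suffices to bound $[Jw]$. Suppose that $w_j=(\psi_j,\omega_j)$ and $F_j$ satisfy \eqref{inhom}, with $[G_j]=1$ for $G_j=Jw_j$, and with $\|F_j\|_{\cH}\to0$. By the triangle inequality, after a translation in $y$ there is $p_j=(t_j,y_j)$ with
\[
 \|(G_j)_{p_j}-G_j^0\|_{C^{0,\tau}(A)}\ge\tfrac14\rho_j^\tau,\qquad \rho_j=t_j+|y_j| .
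\]
Define $w_{j,t}(X)=\big(t^{-1}(\psi_j(tX)-\psi_j(0)),\ \omega_j(tX)\big)$. This pair solves \eqref{inhom} with right side $F_j(tX)$. As $t\downarrow0$ it converges to a pair $w_{j,0}$ with jet $G_j^0$. By dominated convergence, $w_{j,0}$ solves \eqref{inhom} with right side $F_j^0$. Put
\[
 \tilde w_j=\rho_j^{-\tau}(w_{j,\rho_j}-w_{j,0}),\qquad \tilde G_j=J\tilde w_j .
\]
Then $\tilde w_j$ solves \eqref{inhom} with a right side $\tilde F_j$, and for all $p=(t,y)$
\[
 [\tilde G_j]\le1,\qquad \|(\tilde G_j)_p\|_{C^{0,\tau}(A)}\le(t+|y|)^\tau,\qquad \|(\tilde F_j)_p\|_{C^{0,\tau}(A)}\le o(1)(t+|y|)^\tau .
\]
Moreover $\|(\tilde G_j)_p\|_{C^{0,\tau}(A)}\ge1/4$ at some $p=(t,y)$ with $t+|y|=1$. Fix $t_*$ with $(2t_*)^\tau=1/8$. If $t<t_*$, we replace $t$ by $t_*$ and use $[\tilde G_j]\le1$. Thus there are $\tilde p_j$ in a fixed compact subset of $(0,\infty)\times\R$ with
\begin{equation}\label{lower}
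 \|(\tilde G_j)_{\tilde p_j}\|_{C^{0,\tau}(A)}\ge1/8 .
\end{equation}

A subsequence of $\tilde w_j$ converges in $C^1_{\rm loc}$ off the axis to a pair $w$ with $|Jw|\le C|X|^\tau$. Its first component vanishes at the origin. By dominated convergence, $\mathcal B(w,\zeta)=0$ for all test pairs. Lemma \ref{liouville} shows that $w$ has the form \eqref{kernel}, so $Jw$ depends only on $\theta$. The bound $|Jw|\le C|X|^\tau$ then forces $w=0$.

Off the axis, \eqref{inhom} is a divergence form system with smooth coefficients whose principal part is a positive multiple of the Laplacian in each component. The interior Schauder estimate therefore gives $\tilde w_j\to0$ in $C^{1,\tau}_{\rm loc}$ off the axis. This contradicts \eqref{lower}.
\end{proof}

\section{Higher regularity of the defect lines}\label{sec:higher}

Lemma \ref{schauder} is only an a priori estimate, so the implicit function theorem does not apply directly. The following substitute uses majorants, as in~\cite{Fri,Kru}.

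\begin{lemma}\label{abstract}
Let $T:\mathcal X\to\mathcal Y$ be a bounded linear map of Banach spaces with $\|w\|\le C_0\|Tw\|$ for all $w$. Let $\cN(h,w)\in\mathcal Y$ be smooth for $|h|<\delta_1$ and $\|w\|<\delta_1$. Assume that $\partial_h\cN$ is bounded and that $\|D_w\cN-T\|\le1/(2C_0)$. Suppose that for each $h$ near $0$ there is $w_h$ with $\|w_h\|<\delta_1$ and $\cN(h,w_h)=0$. Then $h\mapsto w_h$ is smooth near $0$. If $\cN$ is real analytic, so is $h\mapsto w_h$.
\end{lemma}
\begin{proof}
We have $\|w-w'\|\le2C_0\|\cN(h,w)-\cN(h,w')\|$, so $h\mapsto w_h$ is Lipschitz. The operators $T_h=D_w\cN(h,w_h)$ satisfy $\|w\|\le2C_0\|T_hw\|$. By Taylor's formula,
\[
 T_h\frac{w_{h+t}-w_h}{t}\to-\partial_h\cN(h,w_h)\quad\text{as }t\to0 .
\]
So the difference quotients are Cauchy, $w_h'$ exists, and $T_hw_h'=-\partial_h\cN(h,w_h)$.

The same argument, with induction on $k$, shows that if $T_hf_h=b_h$ and both $T_h$ and $b_h$ are $C^k$ in $h$, then $f_h$ is $C^k$. Taking $f_h=w_h'$, we conclude that $w_h$ is smooth.

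In the analytic case there is $K$ with $\|D^j\cN(h,w_h)\|\le j!\,K^j$ for all $j\ge1$ and all $h$ near $0$. Fix such an $h$, and consider the formal series $c(t)=\sum_{k\ge1}\|w_h^{(k)}\|t^k/k!$. Comparing Taylor coefficients in $\cN(h+t,w_{h+t})=0$, we see that $c(t)$ is majorized, coefficient by coefficient, by
\[
 2C_0\Big(Kt+\sum_{j\ge2}K^j(t+c(t))^j\Big).
\]
The coefficient of $t^k$ in this expression involves only lower coefficients of $c$. Hence $c$ is majorized by the series $c^*$ with $c^*(0)=0$ for which equality holds. By the scalar analytic implicit function theorem, $c^*$ converges near $0$. Thus $\|w_h^{(k)}\|\le k!\,C^k$, uniformly for $h$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anthm}]
Let $\mathcal Y_0$ be the space of $F\in\cH$ that have the shape and parity of a jet and are supported in $\overline{B_1}$. Let $\mathcal Y$ be its quotient by the closed subspace of those $F$ with $(F,\zeta)=0$ for all test pairs.

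Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ near the origin, and $\chi_0\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Put
\[
 \Lambda=(I,0,0,0,0)+\chi_0\,\big(D\Phi-I,\ \omega_0,\ rD\omega_0,\ \lambda^2r^2,\ \lambda^ar^a\big).
\]
By Lemma \ref{hodo}, $\Lambda$ is within $C\varepsilon$ of $(I,0,0,0,0)$ in $\cH$. For $h\in\R$ and $w=(\psi,\omega)\in\mathcal X$ define
\[
 \cN(h,w)=\mathcal P\Big(\Lambda+\big(D(\psi,h\chi),\ \omega,\ rD\omega,\ 0,\ 0\big)\Big)-\mathcal P(\Lambda).
\]
This is supported in $\overline{B_1}$, and we regard it as an element of $\mathcal Y$. By Lemma \ref{nemytskii}, $\cN$ is smooth near $(0,0)$, and it is analytic if $\Psi$ is analytic at $0$.

Let $T$ be the operator $D_w\cN(0,0)$ obtained when $\Lambda$ is replaced by $(I,0,0,0,0)$. By \eqref{hessian}, every representative $F$ of $Tw$ satisfies \eqref{inhom}. So Lemma \ref{schauder} gives $\|w\|_{\mathcal X}\le C_0\|Tw\|_{\mathcal Y}$. The derivative of $\mathcal P$, as a map on $\cH$, is continuous. Hence there is $\delta_1>0$, independent of $\lambda$, such that $\cN$ satisfies the hypotheses of Lemma \ref{abstract} for all small $\lambda$.

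We now produce the solutions $w_h$. For small $h$ let
\[
 \Theta_h(x,y)=(x,\ y+h\chi(x,y)),\qquad w_h=(\phi\circ\Theta_h-\phi,\ \omega_0\circ\Theta_h-\omega_0).
\]
The diffeomorphism $\Theta_h$ preserves $x$. So
\[
 \Phi\circ\Theta_h=(\phi\circ\Theta_h,\ y+h\chi),\qquad v\circ\Phi\circ\Theta_h=\pm(\xi,\ r^{1/2}\,\omega_0\circ\Theta_h).
\]
Thus \eqref{transsys} holds in $B_2$ both for $(\Phi,\omega_0)$ and for $(\Phi\circ\Theta_h,\omega_0\circ\Theta_h)$. The difference of the two functions $\mathcal P$ is supported in $\overline{B_1}$, so it annihilates every test pair.

To estimate $w_h$, note that $Jw_h$ is a combination of the components of $G$ and $G\circ\Theta_h$, with coefficients taken from $I$ and $D\Theta_h$. For $p=(t,y)$ with $t\le4$ and $|y|\le5$,
\[
 (G\circ\Theta_h)_p=G_{(t,\,y+h\chi(0,y))}\circ\Theta_{h,p},\qquad
 \Theta_{h,p}(X)=X+he_3\int_0^1D\chi\big((0,y)+\sigma tX\big)\cdot X\,d\sigma .
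\]
The map $\Theta_{h,p}$ is smooth in $(p,X)$ up to $t=0$, and it takes $A$ into $A'$. By \eqref{Gest}, on this range of $p$ the functions $(G\circ\Theta_h)_p$ satisfy the two bounds in the definition of $\cH$, with constant $C\varepsilon$. Since $(Jw_h)_p=0$ when $t\ge2$ or $|y|\ge3$, we get $\|w_h\|_{\mathcal X}\le C\varepsilon$. Fix $\lambda$ so small that $C\varepsilon<\delta_1$. Then $\cN(h,w_h)=0$ for all small $h$.

By Lemma \ref{abstract}, $h\mapsto w_h$ is smooth, and it is analytic if $\Psi$ is analytic at $0$. Evaluating the first component at the origin is a bounded linear map on $\mathcal X$. By \eqref{normalform} it sends $w_h$ to $\phi(0,h)-\phi(0,0)=g(h)$. This proves the assertion about $\cZ$.

Finally, $\chi=1$ near the origin, so the limit $(Jw_h)^0$ equals $G^h-G^0$. Hence $G^h(\theta)$ has the same regularity in $h$ as $w_h$, for each $\theta$. By the proof of Lemma \ref{hodo}, $G^h$ is the jet obtained by applying the partial Legendre transformation to the model $m_{(g(h),h)}$. For each $\theta$, this jet is an analytic function of the model near $V$. Its differential at $V$ sends a pair \eqref{kernel} with $b_0=0$ to the jet of that pair, and so is injective. Finitely many values of $\theta$ therefore give an analytic embedding of a neighborhood of $V$ in $\cM$. Since $h\mapsto m_{(g(h),h)}$ is continuous by \eqref{holder}, it is smooth, and it is analytic if $\Psi$ is analytic at $0$.
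\end{proof}

\begin{thebibliography}{99}

\bibitem{Alp} O. Alper, Rectifiability of line defects in liquid crystals with variable degree of orientation, \textit{Arch. Ration. Mech. Anal.} 228 (2018).

\bibitem{AHL} O. Alper, R. Hardt, and F.-H. Lin, Defects of liquid crystals with variable degree of orientation, \textit{Calc. Var. Partial Differential Equations} 56 (2017).

\bibitem{Ang} S. Angenent, Nonlinear analytic semiflows, \textit{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \textit{Comm. Partial Differential Equations} 32 (2007).

\bibitem{Eri} J. L. Ericksen, Liquid crystals with variable degree of orientation, \textit{Arch. Ration. Mech. Anal.} 113 (1991).

\bibitem{EPS} J. Escher, J. Pr\"uss, and G. Simonett, A new approach to the regularity of solutions for parabolic equations, in \textit{Evolution Equations}, Dekker, 2003.

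\bibitem{Fri} A. Friedman, On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations, \textit{J. Math. Mech.} 7 (1958).

\bibitem{HL90} R. Hardt and F.-H. Lin, The singular set of an energy minimizing map from $B^4$ to $S^2$, \textit{Manuscripta Math.} 69 (1990).

\bibitem{HL93} R. Hardt and F.-H. Lin, Harmonic maps into round cones and singularities of nematic liquid crystals, \textit{Math. Z.} 213 (1993).

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, and J. Spruck, Regularity in elliptic free boundary problems I, \textit{J. Analyse Math.} 34 (1978).

\bibitem{KPS} H. Koch, A. Petrosyan, and W. Shi, Higher regularity of the free boundary in the elliptic Signorini problem, arXiv:1406.5011.

\bibitem{KRS} H. Koch, A. R\"uland, and W. Shi, Higher regularity for the fractional thin obstacle problem, arXiv:1605.06662.

\bibitem{Kru} B. Krummel, Constant frequency and the higher regularity of branch sets, arXiv preprint, October 2014.

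\bibitem{KW} B. Krummel and N. Wickramasekera, Fine properties of branch point singularities: two-valued harmonic functions, arXiv preprint, 2013.

\bibitem{LPZ} Y. Li, D. Parise, and Y. Zhang, On the regularity of branching loci for $\mathbb Z_2$-harmonic spinors, arXiv:2611.21174.

\bibitem{Lin} F.-H. Lin, On nematic liquid crystals with variable degree of orientation, \textit{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{Sim93} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \textit{J. Differential Geom.} 38 (1993).

\bibitem{Sim97} L. Simon, Schauder estimates by scaling, \textit{Calc. Var. Partial Differential Equations} 5 (1997).

\end{thebibliography}

\end{document}
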